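\documentclass[a4paper,10pt,leqno]{article}
\usepackage{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem*{assume}{Assumptions}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{Rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\pair}[1]{\langle#1\rangle}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\Et}{\mathbf E_t}
\newcommand{\Pt}{\mathbf P_t}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\se}{\mathsf e}

\title{Derivation of singular Vlasov equations from Newton's laws\\ in dimension one}
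\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ Newtonian particles on the circle, in the mean-field scaling, which repel each other through the logarithmic potential or through a Riesz potential $|x|^{-s}$ with $0<s<1/6$. There is no cut-off and no noise. For data with Maxwellian tails, we prove quantitative propagation of chaos towards the corresponding singular Vlasov equation, as long as its solution is smooth. These forces are not locally integrable, and in the Riesz case the limit field is less regular than the density. The proof resums the binary collisions by means of a matching polynomial.
\end{abstract}

\tableofcontents

\section{Introduction and main result}

\subsection{Context and notations}

Our subject is the microscopic origin of the Vlasov system
\begin{equation}\label{V}
\left\{\begin{array}{l}
\partial_tf+v\,\partial_xf+E\,\partial_vf=0,\\
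E=-\partial_x(U*\rho),\qquad \rho=\int_\R f\,dv,\\
f(0,x,v)=f^0(x,v),
\end{array}\right.
\end{equation}
posed on $\Omega=\T\times\R$, where $\T=\R/2\pi\mathbb Z$. The model case is the repulsive Riesz interaction, $\widehat U(k)=|k|^{-\alpha}$ for $k\neq0$. The value $\alpha=2$ gives the Vlasov--Poisson system. For $\alpha=1$ the potential is logarithmic and $E$ is the Hilbert transform of $\rho$, up to a constant factor. For $0<\alpha<1$ the potential behaves like $|x|^{\alpha-1}$ and $E$ has $1-\alpha$ derivatives fewer than $\rho$. In spite of this loss, Chaub \cite{Ch} showed that \eqref{V} is locally well-posed in Sobolev spaces for every $\alpha>0$ (see also \cite{CJ} for $\alpha>3/4$). We ask whether these solutions describe the particle system
\begin{equation}\label{N}
\dot x_i=v_i,\qquad \dot v_i=-\frac1N\sum_{j\neq i}U'(x_i-x_j),\qquad 1\le i\le N.
\end{equation}

We write $z=(x,v)$, $Z=(z_1,\dots,z_N)$, $x_{ij}=x_i-x_j$, and $|x|$ for the distance to $0$ in $\T$. The empirical measure is $\mu=\frac1N\sum_i\delta_{z_i}$, and $\pair{\varphi,\mu}=\int\varphi\,d\mu$.

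\begin{assume}
{\rm(A1)} The potential $U\in C^2(\T\setminus\{0\})$ is even, tends to $+\infty$ at $0$, and for some $s\in(0,1/6)$,
\[
|U^{(j)}(x)|\le C|x|^{-s-j},\qquad j=0,1,2.
\]
{\rm(A2)} The function $f$ solves \eqref{V} on $[0,T]$, has mass one, and $f=e^h$ with $h=-v^2/2+g$, where $g$ is continuous and $\sup_{t\le T}\norm{g(t)}_{W^{20,\infty}(\Omega)}<\infty$.
\end{assume}

Assumption (A1) covers the Riesz interactions with $5/6<\alpha\le1$. By conservation of energy, \eqref{N} has a global flow on the set of configurations with distinct positions, and this flow preserves Lebesgue measure. Let $F_N(t)$ be the density of $Z_t$ when $Z_0$ has density $(f^0)^{\otimes N}$, and let $F_{N,n}(t)$ be its $n$-particle marginal.

\begin{theorem}\label{T1}
Assume {\rm(A1)} and {\rm(A2)}. There is $C>0$ such that, for all $1\le n\le N$ and $t\in[0,T]$,
\begin{equation}\label{chaos}
\norm{F_{N,n}(t)-f(t)^{\otimes n}}_{L^1(\Omega^n)}\le C\sqrt{n/N}+CN^{-1/C},
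\end{equation}
and for every measurable $\varphi$ with $|\varphi|\le1$ and every $M\ge0$,
\begin{equation}\label{fluct}
\mathbb P\Big(|\pair{\varphi,\mu(t)-f(t)}|\ge MN^{-1/2}\Big)\le Ce^{-M^2/C}+CN^{-1/C}.
\end{equation}
Moreover, if $f^0=e^{-v^2/2+g^0}$ is a probability density and $g^0$ is smooth and bounded with all its derivatives, then \eqref{V} has a solution satisfying {\rm(A2)} for some $T>0$.
\end{theorem}

There is no smallness condition on $T$ or on the data, and no stability condition.

\medskip
The mean-field limit is classical for Lipschitz forces \cite{BH,Do}. It was extended to bounded forces by Jabin and Wang \cite{JW}, and to weak singularities by Hauray and Jabin \cite{HJ}. The one-dimensional Coulomb force, which is bounded, is treated in \cite{Ha}. Stronger singularities can be reached with an $N$-dependent cut-off \cite{LP}, or for monokinetic data \cite{Se}. For data with a spread in velocity, without cut-off or noise, the best results known to us come from the duality method. Bresch, Duerinckx and Jabin \cite{BDJ} treat all forces in $L^2_{\rm loc}$. Duerinckx and Jabin \cite{DJ} go further and reach the planar Coulomb force. In dimension one their theorem allows forces of size $|x|^{-a}$ with $a<(\sqrt5-1)/2\approx0.62$, without any assumption of sign or structure. With a vanishing noise and in dimension $d\ge2$, Nam and Nguyen \cite{NN} reach $a<(d+1)/2$.

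The last two works exploit the smoothing effect of free transport. As pointed out in \cite{DJ}, this mechanism stops at forces in $H^{-1/2}_{\rm loc}$, a space to which the three-dimensional Coulomb force just fails to belong. In dimension one the logarithmic interaction is at the same borderline. Theorem \ref{T1} allows $1\le a<7/6$, so it includes the borderline case and goes past it. To our knowledge it is the first derivation from \eqref{N}, for such data, with a force that is not locally integrable, and the first in which the limit field loses derivatives.

\begin{Rem}
The proof uses dimension one in an essential way, and we do not claim that the exponent $1/6$ is optimal. Some restriction on $s$ is to be expected. For $U=|x|^{-s}$, a formal count gives about $N$ binary and $N^{2-1/s}$ ternary collisions per particle and unit time. This suggests that \eqref{V} is the right limit only for $s<1/2$. The range $1/6\le s<1/2$ remains open.
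\end{Rem}

\subsection{Sketch of the proof}

By Liouville's theorem, the logarithm of $F_N(t)/f(t)^{\otimes N}$ at the point $Z_t$ is
\[
L_t=\sum_ih(0,z_i(0))-\sum_ih(t,z_i(t)).
\]
Theorem \ref{T1} follows from the fact that this quantity stays of order one.

\begin{theorem}\label{T2}
Assume {\rm(A1)} and {\rm(A2)}. There is $C>0$ such that, for all $N\ge1$, $t\in[0,T]$ and $M\ge0$,
\[
\mathbb P(L_t>M)\le Ce^{-M/C}+CN^{-1/C}.
\]
\end{theorem}

The relative entropy method \cite{Yau,JW} would estimate the entropy production $\dot L_t$, but here $\dot L_t$ is not even integrable with respect to $f^{\otimes N}$. On the other hand, a binary collision in dimension one only exchanges two velocities, a fact well known in kinetic theory \cite{FBC}. The singular part of $\dot L_t$ should therefore be a time derivative. The difficulty is that each particle collides about $N$ times, and the corrector that we add to $L_t$ must itself be insensitive to these collisions.

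We solve this problem with the matching polynomial
\[
\cM(\zeta)=\sum_{\mathfrak m}\ \prod_{\{i,j\}\in\mathfrak m}(-w_{ij})\prod_{m\text{ unmatched}}(\zeta-v_m),
\]
where $\mathfrak m$ runs over the families of disjoint pairs of particles and $w_{ij}\ge0$ is the short-range interaction energy of a pair. In the time derivative of $\cM$, the short-range force $w'_{ij}$ appears only in the products $w'_{ij}(w_{im}-w_{jm})$, which are integrable.

For inverse-square potentials these three-body terms cancel, and $\cM$ generates the integrals of motion of Sawada and Kotera \cite{SK} (see also \cite{Wo}). Our system is not integrable. What we use is the theorem of Heilmann and Lieb \cite{HL} that $\cM$ has only real roots. As in \cite{Go}, it attaches a probability measure on $\R$ to each particle. Replacing velocities by these measures gives a \emph{dressed} empirical measure which solves a Vlasov equation up to explicit errors.

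From the dressed measure we build a functional $\Lambda$, close to $\sum_ih(t,z_i)$, whose derivative is of order one up to a deterministic term. All estimates are proved under the product measure. They are transferred to the dynamics by a bootstrap on the bound $L_t\le\varepsilon\log N$, so that we never compare two trajectories.

Theorem \ref{T2} is proved in Sections 2, 3 and 4, and Theorem \ref{T1} in Section 5.

\section{Beginning of the proof of Theorem 2}

Constants do not depend on $N$ or $t$, and we may assume that $N$ is large and that $U\ge0$. Set
\[
\kappa=\tfrac16-s,\qquad \varepsilon=\kappa/4,\qquad \ell=N^{-3/4},\qquad \ell_1=N^{-3},
\]
so that
\begin{equation}\label{exps}
\ell^{1-2s}=N^{-1/2-3\kappa/2},\qquad \ell^{-1-2s}=N^{1-3\kappa/2},\qquad \ell^{-2s}\le N^{1/4},\qquad \ell^{1-s}\le N^{-5/8}.
\end{equation}
Let $\chi$ be smooth and even, with $0\le\chi\le1$, $\chi=1$ on $[-\frac12,\frac12]$, and support in $[-1,1]$. Put $U_a=U\chi(\cdot/a)$. With a constant $r\in(0,1)$ to be chosen in Proposition \ref{Pstatic}, we define
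\[
K=-(U-U_\ell)',\qquad V=U_r-U_\ell,\qquad w_{ij}=\tfrac1NU_\ell(x_{ij}),\qquad w'_{ij}=\tfrac1NU_\ell'(x_{ij}),
\]
\[
\sigma_i=\sum_{j\neq i}w_{ij},\qquad \sigma=\max_i\sigma_i,\qquad w^\flat_{ij}=\tfrac1N(U_\ell-U_{\ell_1})(x_{ij}),\qquad \sigma^\flat=\max_i\sum_{j\ne i}w^\flat_{ij}.
\]
The functions $K$ and $V$ vanish near $0$, $K$ is odd, and
\begin{equation}\label{KV}
|V^{(j)}(x)|\le C(\ell+|x|)^{-s-j}\quad(j\le2),\qquad |K^{(j)}(x)|\le C(\ell+|x|)^{-1-s-j}\quad(j\le1).
\end{equation}
A particle is called \emph{close} if another one lies within distance $2\ell_1$ of it.

\subsection{Preliminary lemmas}

We denote by $\Pt$ and $\Et$ the probability $f(t)^{\otimes N}$ and its expectation, and we set $\xi=\mu-f(t)$. The norms $\norm{\cdot}_p$ are taken with respect to tensor powers of $f(t)$. Note that $\rho$ is bounded. Let
\[
\mathcal H=\frac12\sum_iv_i^2+\frac1N\sum_{i<j}U(x_{ij}),\qquad \cE=\{\mathcal H\le N^{3/2}\}.
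\]
The set $\cE$ is invariant under the flow, and $\Pt(\cE^c)\le CN^{-1/2}$ by Markov's inequality.

\begin{definition}
Let $X,X'$ be functions of $(t,Z)$. We write $X\prec X'$ if, for all $\delta,D>0$, we have $\Pt(\cE\cap\{|X|>N^\delta X'\})\le C_{\delta,D}N^{-D}$. We say that $X$ is \emph{negligible} if $\Et[\one_\cE|X|]\le CN^{-\kappa/2}$, and \emph{almost deterministic} if it is the sum of a negligible term and of a bounded function of $t$, which may depend on $N$.
\end{definition}

For a kernel $k$ on $\Omega^p$, let $\bar k$ be the kernel obtained by subtracting the $f(t)$-mean in each variable in turn. Sums over distinct indices are written $\sum^*$. For $p=2$ we put $Y[k]=N^{-1}\sum^*\bar k(z_i,z_j)$, so that
\begin{equation}\label{UV}
N\pair{k,\xi^{\otimes2}}=Y[k]+N^{-1}\sum_i\bar k(z_i,z_i).
\end{equation}
Hoeffding's decomposition gives the standard bound
\begin{equation}\label{var}
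\operatorname{Var}\sum\nolimits^*k(z_{i_1},\dots,z_{i_p})\le C\sum_{\emptyset\ne S\subset\{1,\dots,p\}}N^{2p-|S|}\,\big\|\Et[k\,|\,(z_j)_{j\in S}]\big\|_2^2 .
\end{equation}
The next lemma is a special case of \cite[Theorem 3.3]{GLZ}, combined with the decoupling inequality of \cite{PM}. The four parameters of that theorem satisfy $A\le4\norm k_\infty$, $B\le4\sqrt N\norm k_\infty$ and $C,D\le N\norm k_2$.

\begin{lemma}\label{GLZ}
There is a universal $C_0$ such that, for every bounded kernel $k$ on $\Omega^2$ and $M\ge1$,
\[
\Pt\Big(|Y[k]|>C_0M\norm k_2+C_0M^2N^{-1/2}\norm k_\infty\Big)\le C_0e^{-M}.
\]
\end{lemma}

The errors coming from short distances will be measured with the weights
\[
\omega_2=\frac{\one_{|x_{12}|\le\ell}}{|x_{12}|^{2s}},\qquad
\omega_3=\sum_{\text{permutations of }1,2,3}\ \frac{\one_{|x_{12}|\le\ell}}{|x_{12}|^s(|x_{12}|+|x_{13}|)^{1+s}}.
\]
A \emph{short-range statistic} is a sum $X=N^{-1}\sum^*b_2(z_i,z_j)+N^{-2}\sum^*b_3(z_i,z_j,z_m)$ with deterministic kernels such that $|b_p|\le C\omega_p$.

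\begin{lemma}\label{short}
A short-range statistic satisfies $\Et|X|\le CN\ell^{1-2s}$ and $\Et|X-\Et X|\le CN^{-3\kappa/4}$.
\end{lemma}

\begin{proof}
Integrating $\omega_3$ in any one variable gives at most $C\min(|y|^{-2s},\ell^{1-s}|y|^{-1-s})$, where $y$ is the difference of the two remaining positions. This function also dominates $\omega_2$. Its integral is $O(\ell^{1-2s})$ and the integral of its square is $O(\ell^{1-4s})$. This proves the first bound.

The triples of diameter at most $N^{-3/2}$ contribute $CN\cdot N^{-\frac32(1-2s)}=CN^{-3\kappa}$ to $\Et|X|$. On the other triples, the integral of $\omega_3^2$ is $O(N^{6s})$. By \eqref{var}, the variance of what remains of $X$ is at most
\[
C\big(N\ell^{2-4s}+\ell^{1-4s}+N^{6s-1}\big)\le CN^{-3\kappa/2}.\qedhere
\]
\end{proof}

Most remainders will be bounded by the product of the two quantities
\[
\cX=N\ell^{1-2s}+N^{-1}\sum\nolimits^*\omega_2(x_i,x_j)+N^{-2}\sum\nolimits^*\omega_3(x_i,x_j,x_m),\qquad \varsigma=N^{-1/2}+\min(1,\sigma).
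\]
We record that
\begin{equation}\label{sumw}
\sum\nolimits^*\big(w_{ij}+|x_{ij}||w'_{ij}|\big)\le C\ell^s\cX,\qquad
|U_\ell'(x_{12})|\,|U_\ell(x_{13})-U_\ell(x_{23})|\le C\omega_3 .
\end{equation}
The first bound is clear. If $|x_{13}|\ge2|x_{12}|$, the second follows from the mean value theorem. Otherwise $|x_{13}|,|x_{23}|\le3|x_{12}|$, and we bound the two terms of the difference separately.

\begin{lemma}\label{typ}
\begin{itemize}
\item[(i)] $\sup_x\frac1N\sum_j(\ell+|x-x_j|)^{-2s}\prec1$ and $\sup_x\frac1N\sum_j(\ell+|x-x_j|)^{-1-s}\prec\ell^{-s}$.
\item[(ii)] $\sigma^\flat\prec N^{-1/2-\kappa/2}$.
\item[(iii)] For each fixed $p\ge1$, the $\Pt$-probability that at least $2p$ particles are close is $O(N^{-p})$.
\item[(iv)] If $X\prec\varsigma\cX$ and $|X|\le N^C\cX$ on $\cE$, then $X$ is negligible.
\end{itemize}
\end{lemma}

\begin{proof}
Since $N\ell=N^{1/4}$, Bernstein's inequality shows that every arc of length $\ell$ contains at most $CN\ell$ particles, outside an event of probability $O(N^{-D})$ for all $D$. This gives (i). Given $z_i$, the terms of $\sum_jw^\flat_{ij}$ are independent, nonnegative and $O(N^{3s-1})$, and their sum has mean $O(\ell^{1-s})$. Bernstein's inequality then gives (ii).

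If $2p$ particles are close, the pairs at distance at most $2\ell_1$ contain a forest with $p$ edges. There are at most $N^{2p}$ such forests, each of probability $O(\ell_1^p)$. This proves (iii).

If no particle is close, then $\sigma=\sigma^\flat$. Hence (ii) and (iii) give $\Et[\one_\cE\varsigma]\le CN^{-1/2}$. As $\varsigma\le2$, Lemma \ref{short} yields
\[
\Et[\one_\cE\varsigma\cX]\le CN^{-1/2}\Et\cX+2\Et|\cX-\Et\cX|\le CN^{-3\kappa/4}.
\]
The exceptional event in the definition of $\prec$ is handled by H\"older's inequality, since $\omega_2,\omega_3\in L^{5/4}$ and therefore $\norm\cX_{5/4}\le CN$.
\end{proof}

The crude bound $|X|\le N^C\cX$ will be obvious whenever we use (iv), and we shall not repeat it.

\subsection{Setting up the bootstrap}

We need some freedom in the initial time and the initial law. Let $t_*\in[0,T]$, and suppose that $Z_{t_*}$ has a density bounded by $e^Bf(t_*)^{\otimes N}$. We denote the corresponding probability and expectation by $\mathbb P$ and $\mathbb E$, and we set
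\[
L_t=\sum_ih(t_*,z_i(t_*))-\sum_ih(t,z_i(t)),\qquad \tilde L_t=L_t+\cP(Z_t),\qquad \cP=\frac1N\sum_{i<j}U_{\ell_1}(x_{ij})\ge0 .
\]
As the flow preserves Lebesgue measure, every $\Phi\ge0$ satisfies
\begin{equation}\label{dom}
\mathbb E\big[e^{-L_t}\Phi(Z_t)\big]\le e^B\,\Et\Phi .
\end{equation}
Apply the inequality $y\le e^y$ to $y=\log\Phi(Z_t)-B-L_t$. For $B\ge0$ and any event $A$ on which $\Phi(Z_t)\ge1$, we obtain
\begin{equation}\label{ent}
\mathbb E[\one_A\log\Phi(Z_t)]\le B+\mathbb E[\one_AL_t^+]+\Et\Phi .
\end{equation}
Collisions may be extremely brief. The next lemma shows that it is nevertheless enough to watch the system at polynomially many times.

\begin{lemma}\label{slow}
Consider a trajectory in $\cE$ with at most $40$ close particles at time $t'$. Then $|\tilde L_t-\tilde L_{t'}|\le C$ for $|t-t'|\le TN^{-10}$.
\end{lemma}

\begin{proof}
Up to a constant, $\tilde L_t=\frac12\sum v_i^2+\cP-\sum g(t,z_i)$. On $\cE$ we have $|v_i|\le N$. The quantity $\frac12\sum v_i^2+\cP=\mathcal H-\frac1N\sum_{i<j}(U-U_{\ell_1})(x_{ij})$ thus has derivative $O(N^6)$. A particle which is not close at time $t'$ stays at distance at least $\ell_1$ from all others, so that $\dot v_i=O(N^4)$. Since
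\begin{equation}\label{geq}
\partial_tg=-v\,\partial_xg-E\,\partial_vg+vE,
\end{equation}
the derivative of $g(t,z_i)$ is then $O(N^4)$. Each of the other particles contributes at most $2\norm g_\infty$.
\end{proof}

\section{Estimates of the entropy production}

\subsection{Introduction of the dressed empirical measure}

For $A\subset[N]=\{1,\dots,N\}$ and $y\in\mathbb C^N$, let
\[
\cM_A=\sum_{\mathfrak m}\ \prod_{\{i,j\}\in\mathfrak m}(-w_{ij})\prod_{m\in A\text{ unmatched}}y_m ,
\]
where $\mathfrak m$ runs over the families of disjoint pairs in $A$, including the empty one. Unless stated otherwise we evaluate at $y_m=\zeta-v_m$, with $\zeta\in\mathbb C\setminus\R$. We set
\[
G_i^A=\frac{\cM_{A\setminus i}}{\cM_A},\qquad G_i^0=\frac1{y_i},\qquad G_S=\frac{\cM_{[N]\setminus S}}{\cM_{[N]}},\qquad \partial_a=\sum_ma_m\partial_{y_m}\quad(a\in\mathbb C^N).
\]
We write $G_i,G_{ij},G_{ijm}$ for $G_S$ with $|S|=1,2,3$. Each $G_S$ is a product of $|S|$ factors of the form $G_i^A$. Distinguishing whether $i$ is matched or not gives
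\begin{equation}\label{rec}
\cM_A=y_i\cM_{A\setminus i}-\sum_{j\in A\setminus i}w_{ij}\cM_{A\setminus\{i,j\}},\qquad\text{that is}\qquad \frac1{G_i^A}=y_i-\sum_{j\in A\setminus i}w_{ij}G_j^{A\setminus i}.
\end{equation}
The first part of the next lemma goes back to \cite{HL,Go}.

\begin{lemma}\label{match}
We have $\cM_A\ne0$ and $G_i^A(\zeta)=\int(\zeta-\lambda)^{-1}\nu_i^A(d\lambda)$, where $\nu_i^A$ is a finitely supported probability measure on $\{|\lambda|\le\max_j|v_j|+2\sqrt\sigma\}$. The measure $\nu_i=\nu_i^{[N]}$ has mean $v_i$ and variance $\sigma_i$.

Moreover, let $\eta=|\operatorname{Im}\zeta|\le1$ and $\hat G=|G_i^A|+|G_i^0|$. Then
\[
\hat G\le\frac2\eta,\qquad \int_\R\hat G^2\,d\operatorname{Re}\zeta\le\frac{4\pi}\eta,\qquad |\partial_aG_i^A|\le\frac{|a|_\infty}{\eta}|G_i^A|,
\]
\[
|G_i^A-G_i^0|\le\min(1,\sigma_i)\,\eta^{-2}\hat G,\qquad |\partial_a(G_i^A-G_i^0)|\le C\min(1,\sigma_i)\,|a|_\infty\eta^{-3}\hat G .
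\]
\end{lemma}

\begin{proof}
By conjugation we may take $\operatorname{Im}\zeta>0$. Induction on $|A|$ in \eqref{rec} shows that $\cM_A\neq0$, that $\operatorname{Im}G_i^A<0$, and that
\begin{equation}\label{ward}
|\operatorname{Im}G_i^A|=|G_i^A|^2\Big(\eta+\sum_jw_{ij}|\operatorname{Im}G_j^{A\setminus i}|\Big).
\end{equation}
Thus $G_i^A$ is a real rational function which maps the upper half-plane into the lower one, with $\zeta G_i^A\to1$ at infinity. Its poles are therefore real and simple, with positive residues of sum one. If $\sigma>0$ and $\zeta$ is real with $|\zeta|>\max|v_j|+2\sqrt\sigma$, another induction gives $|G_i^A|\le\sigma^{-1/2}$, which locates the poles. The case $\sigma=0$ is trivial. The mean and variance are read from $1/G_i=\zeta-v_i-\sigma_i/\zeta+O(\zeta^{-2})$.

The two bounds on $\hat G$ follow from the integral representation. Next, \eqref{rec} gives
\begin{equation}\label{der}
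\partial_aG_i^A=-(G_i^A)^2\Big(a_i-\sum_jw_{ij}\partial_aG_j^{A\setminus i}\Big),\qquad G_i^A-G_i^0=G_i^0G_i^A\sum_jw_{ij}G_j^{A\setminus i}.
\end{equation}
The first identity and \eqref{ward} yield $|\partial_aG_i^A|\le|a|_\infty|\operatorname{Im}G_i^A|/\eta$ by induction. The last two bounds follow from \eqref{der} if $\sigma_i\le1$, and from the triangle inequality otherwise.
\end{proof}

\begin{definition}
The dressed empirical measure is $\tilde\mu=\frac1N\sum_i\delta_{x_i}\otimes\nu_i$. We set $\tilde\xi=\tilde\mu-f(t)$ and $\Delta=\tilde\mu-\mu$.
\end{definition}

The measures $\tilde\mu$ and $\mu$ have the same marginal in $x$. On $\cE$, all the $\nu_i^A$ are supported in $(-N,N)$. By Taylor's formula, with suprema over $|v|\le N$,
\begin{equation}\label{taylor}
\Big|\int\varphi\,d\nu_i-\varphi(v_i)\Big|\le\min\big(2\sup|\varphi|,\ \sigma_i\sup|\varphi''|\big).
\end{equation}

For $\varphi(x,v)$, we denote by $\varphi_x[v_1,\dots,v_p]$ the divided difference of $\varphi(x,\cdot)$. It is an average of $\partial_v^{p-1}\varphi(x,\cdot)/(p-1)!$ over the convex hull of the nodes. We use the norm
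\[
\norm\varphi_*=\max_{j\le6}\ \sup_{x\in\T,\,|v|\le2N}|\partial_v^j\varphi|.
\]
Following Helffer and Sj\"ostrand \cite{HS}, we put $\varphi_c=\varphi\,\chi(v/2N)$ and, for $\zeta=\lambda+iu$,
\[
\gamma(x,\zeta)=-\frac1\pi\,\partial_{\bar\zeta}\Big[\chi(u)\sum_{j\le5}\partial_v^j\varphi_c(x,\lambda)\frac{(iu)^j}{j!}\Big].
\]
Then $\gamma$ is compactly supported in $\{\eta\le1\}$, with $|\gamma|\le C\norm\varphi_*\eta^5$ and $|\partial_x\gamma|\le C\norm{\partial_x\varphi}_*\eta^5$. The Cauchy--Pompeiu formula gives, for $p\le4$ and $|v_j|<N$,
\begin{equation}\label{HSf}
\int_{\mathbb C}\gamma(x,\zeta)\prod_{j=1}^p(\zeta-v_j)^{-1}\,d\lambda\,du=\varphi_x[v_1,\dots,v_p].
\end{equation}
As a first application, \eqref{der} gives $G_i-G_i^0-\sum_jw_{ij}(G_i^0)^2G_j^0=\sum_jw_{ij}G_i^0(G_{ij}-G_i^0G_j^0)$. Integrating against $\gamma$ and using Lemma \ref{match}, we find that on $\cE$
\begin{equation}\label{first}
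\Big|\int\varphi(x_i,\cdot)\,d\nu_i-\varphi(z_i)-\sum_{j\neq i}w_{ij}\varphi_{x_i}[v_i,v_i,v_j]\Big|\le C\norm\varphi_*\sum_{j\ne i}w_{ij}\min(1,\sigma_i+\sigma_j).
\end{equation}

\subsection{The equation for the dressed measure}

Let $\se=K*\mu$ be the field without its short-range part, and let $\se_i=\se(x_i)$. Then $\dot v_i=\se_i-\sum_jw'_{ij}$. The following proposition is the key point of the proof.

\begin{prop}\label{Pdress}
Let $\varphi(x,v)$ be a function such that $\partial_v^j\varphi$ and $\partial_x\partial_v^j\varphi$ are continuous for $j\le6$. Along any trajectory in $\cE$,
\begin{equation}\label{dressed}
N\frac d{dt}\pair{\varphi,\tilde\mu}=N\pair{v\,\partial_x\varphi+\se\,\partial_v\varphi,\tilde\mu}+\cB_1(\varphi)+\cB_2(\varphi),
\end{equation}
where $\cB_1,\cB_2$ are linear in $\varphi$ and satisfy
\begin{equation}\label{Bb}
|\cB_1(\varphi)|\le C\ell^s\cX\norm{\partial_x\varphi}_*,\qquad |\cB_2(\varphi)|\le C(1+\ell^s\norm\se_\infty)\,\cX\norm\varphi_* .
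\end{equation}
The differences $\cB_p-\cB_p^0$ satisfy the same bounds with an extra factor $\min(1,\sigma)$, where
\begin{align*}
\cB_1^0(\varphi)&=-\sum_{i\ne j}w_{ij}(\partial_x\varphi)_{x_i}[v_i,v_j]-\sum_{i<j}w'_{ij}(\varphi_{x_i}-\varphi_{x_j})[v_i,v_j],\\
\cB_2^0(\varphi)&=\sum_{i\neq j}w_{ij}(\se_j-\se_i)\varphi_{x_i}[v_i,v_i,v_j,v_j]\\
&\qquad-\sum_{i<j}\sum_{m\ne i,j}w'_{ij}(w_{im}-w_{jm})\sum_{n\in\{i,j,m\}}\varphi_{x_n}[v_i,v_j,v_m,v_n].
\end{align*}
\end{prop}

\begin{proof}
Fix $\zeta$ and write $\gamma_i=\gamma(x_i,\zeta)$, $\gamma_i'=\partial_x\gamma(x_i,\zeta)$ and $\partial_\gamma=\sum_i\gamma_i\partial_{y_i}$. By \eqref{HSf}, $N\pair{\varphi,\tilde\mu}$ is the integral in $\zeta$ of $\sum_i\gamma_iG_i$.

Evaluate $\cM=\cM_{[N]}$ at $y_i=\zeta-v_i+\theta\gamma_i$, with $\theta$ small. Then $\sum_i\gamma_iG_i=\partial_\theta\log\cM|_{\theta=0}$, and
\[
\dot y_i=\sum_jw'_{ij}-\se_i+\theta\gamma_i'v_i,\qquad \dot w_{ij}=w'_{ij}\big(y_j-y_i+\theta(\gamma_i-\gamma_j)\big).
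\]
Since $\dot\cM/\cM=\sum_i\dot y_iG_i-\sum_{i<j}\dot w_{ij}G_{ij}$ and $w'_{ji}=-w'_{ij}$, we get
\[
\frac{\dot\cM}{\cM}=\sum_{i<j}w'_{ij}\big[G_i-G_j+(y_i-y_j)G_{ij}\big]-\sum_i\se_iG_i+\theta\Big[\sum_i\gamma_i'v_iG_i-\sum_{i<j}w'_{ij}(\gamma_i-\gamma_j)G_{ij}\Big].
\]
By \eqref{rec}, $G_i=y_jG_{ij}-\sum_{m\ne i,j}w_{jm}G_{ijm}$, and likewise with $i$ and $j$ exchanged. Hence
\[
G_i-G_j+(y_i-y_j)G_{ij}=\sum_{m\neq i,j}(w_{im}-w_{jm})G_{ijm}.
\]
We now differentiate at $\theta=0$ and use two identities. The first is $v_iG_i=(\zeta G_i-1)-\sum_jw_{ij}G_{ij}$, which is \eqref{rec}. For the second, $\partial_{y_m}G_i=\partial_{y_i}G_m$ and \eqref{der} give
\[
\partial_\gamma\sum_i\se_iG_i=\sum_i\gamma_i\se_i\,\partial_\zeta G_i+\sum_{i\ne j}\gamma_iw_{ij}G_i^2\,\partial_{a^i}G_j^{[N]\setminus i},\qquad a^i=(\se_m-\se_i)_{m}.
\]
We arrive at
\[
\frac d{dt}\sum_i\gamma_iG_i=\sum_i\gamma_i'(\zeta G_i-1)-\sum_i\gamma_i\se_i\,\partial_\zeta G_i+I_1+I_2,
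\]
where
\begin{align*}
I_1&=-\sum_{i\ne j}\gamma_i'w_{ij}G_{ij}-\sum_{i<j}w'_{ij}(\gamma_i-\gamma_j)G_{ij},\\
I_2&=-\sum_{i\ne j}\gamma_iw_{ij}G_i^2\,\partial_{a^i}G_j^{[N]\setminus i}+\sum_{i<j}\sum_{m\neq i,j}w'_{ij}(w_{im}-w_{jm})\,\partial_\gamma G_{ijm}.
\end{align*}
Since $\zeta G_i-1=\int\lambda(\zeta-\lambda)^{-1}d\nu_i$ and $-\partial_\zeta G_i=\int(\zeta-\lambda)^{-2}d\nu_i$, the first two sums integrate to the first term on the right of \eqref{dressed}. We define $\cB_p$ as the integral of $I_p$. By \eqref{HSf}, replacing each factor $G_i^A$ by $G_i^0$ turns $\cB_p$ into $\cB_p^0$.

Each term of $I_1$ and $I_2$ contains a product of two or three factors $G_i^A$, at most one of which is differentiated. By Lemma \ref{match} and the Cauchy--Schwarz inequality, such a product is $O(\eta^{-3})$ in $L^1(d\operatorname{Re}\zeta)$. The replacement changes it by $O(\min(1,\sigma)\eta^{-5})$ in the same norm. If a derivative $\partial_a$ is present, both bounds carry a factor $\sup_{\operatorname{Re}\zeta}|a|_\infty$. The negative powers of $\eta$ are absorbed by the bounds on $\gamma$ and $\partial_x\gamma$, and we conclude with \eqref{sumw}.
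\end{proof}

The kinetic energy is not bounded, and we treat it directly. By Lemma \ref{match},
\begin{equation}\label{kin}
N\pair{v^2/2,\tilde\mu}=\frac12\sum_iv_i^2+\sum_{i<j}w_{ij},\qquad\text{so that}\qquad N\frac d{dt}\pair{v^2/2,\tilde\mu}=N\pair{\se\,v,\tilde\mu}.
\end{equation}

\subsection{Introduction of the functional $\Lambda$}

Dressing takes care of the distances below $\ell$. For those between $\ell$ and $r$ a single quadratic corrector is enough. We define the symmetric kernels
\[
q(z,z')=h_x[v,v,v']+h_{x'}[v',v',v]=-1+g_x[v,v,v']+g_{x'}[v',v',v],\qquad \psi=V(x-x')\,q(z,z').
\]
By (A2), $q$ is bounded with its derivatives up to order $18$. We set
\[
\Lambda_t(Z)=N\pair{h,\tilde\mu}+\frac N2\pair{\psi,\tilde\xi^{\otimes2}},\qquad \phi(z)=\pair{\psi(z,\cdot),\tilde\xi},\qquad \phi^0(z)=\pair{\psi(z,\cdot),\xi}.
\]

\begin{lemma}\label{tests}
Let $F(z,z')$ be a deterministic kernel, $N^C$-Lipschitz in $z$, such that $|\partial_{v'}^jF|\le C(\ell+|x-x'|)^{-2s}$ for $j\le2$. Then
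\[
\sup_{x,\,|v|\le2N}|\pair{F(z,\cdot),\xi}|\prec N^{-1/2},\qquad \sup_{x,\,|v|\le2N}|\pair{F(z,\cdot),\Delta}|\prec\min(1,\sigma).
\]
In particular $\norm{\phi^0}_*\prec N^{-1/2}$ and $\norm\phi_*\prec\varsigma$. Moreover,
\[
\norm{\partial_x\phi^0}_*+\norm\se_\infty+\norm{K*\xi}_\infty\prec\ell^{-s},\qquad \norm{\partial_x(\phi-\phi^0)}_*\prec\ell^{-s}\min(1,\sigma).
\]
\end{lemma}

\begin{proof}
For fixed $z$ we have $\norm{F(z,\cdot)}_2\le C$ and $|F|\le CN^{1/4}$. The first bound follows from Bernstein's inequality and a union bound over a net of polynomial size. The others follow from \eqref{KV}, \eqref{taylor} and Lemma \ref{typ}(i).
\end{proof}

We first compare $\Lambda_t$ with $\sum_ih(t,z_i)$.

\begin{prop}\label{Pstatic}
If $r$ is small enough, there exist a bounded function $a(t)$, depending on $N$, and sets $\cG_t\subset\cE$ with $\Pt(\cE\setminus\cG_t)\le CN^{-20}$, for which the following holds. Configurations in $\cG_t$ have at most $40$ close particles, and
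\[
\Psi_t=\Lambda_t-\sum_ih(t,z_i)+\cP-a(t)
\]
satisfies $|\Psi_t|\le\frac\varepsilon4\log N$ on $\cG_t$ and $\Et[\one_{\cG_t}e^{2|\Psi_t|}]\le C$.
\end{prop}

\begin{proof}
We discard a finite number of events of probability $O(N^{-20})$, and $\cG_t$ is what remains of $\cE$. By Lemma \ref{typ} we may assume that at most $40$ particles are close and that $\sigma^\flat\le N^{-1/2-\kappa/3}$. If $i$ is not close, then $w_{ij}=w_{ij}^\flat$ and $\sigma_i\le\sigma^\flat$.

We use \eqref{first} for the particles which are not close, and the trivial bound in \eqref{taylor} for the others. This gives
\[
N\pair{g,\Delta}=\sum_{i\ne j}w^\flat_{ij}\,g_{x_i}[v_i,v_i,v_j]+O\big(1+N(\sigma^\flat)^2\big).
\]
Together with \eqref{kin}, we obtain $N\pair{h,\Delta}+\cP=\sum_{i<j}w^\flat_{ij}q(z_i,z_j)+O(1)$. Let $a(t)$ be the $\Pt$-mean of this sum. The linear part of its Hoeffding decomposition is a sum of $N$ independent centered terms of size $O(\ell^{1-s})$, hence is $\prec N^{-1/8}$. Its quadratic part is $Y[\frac12(U_\ell-U_{\ell_1})q]$.

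Next, \eqref{taylor} and Lemma \ref{typ}(i) give $\norm{\phi-\phi^0}_*\prec\sigma^\flat+\ell^{-s}/N\le2N^{-1/2}$ on the configurations that we have kept. Therefore
\[
N\pair{\psi,\tilde\xi^{\otimes2}}-N\pair{\psi,\xi^{\otimes2}}=N\pair{\phi+\phi^0,\Delta}\prec(1+N\sigma^\flat)N^{-1/2}\le2N^{-\kappa/3}.
\]
In \eqref{UV} for $\psi$ the diagonal term is $O(1)$, because $V(0)=0$ and $\norm V_{L^1}\le C$. We have shown that
\[
\Psi_t=Y[k_0]+O(1),\qquad k_0=\tfrac12(U_r-U_{\ell_1})(x-x')\,q(z,z').
\]
Now $\norm{k_0}_\infty\le CN^{1/2-3\kappa}$, and $\norm{k_0}_2\le Cr^{1/3}$ with $C$ independent of $r$. We fix $r$ so that $C_0\norm{k_0}_2\le\varepsilon/100$. For $N$ large, Lemma \ref{GLZ} gives
\[
\Pt\big(|Y[k_0]|>\varepsilon M/100+1\big)\le C_0e^{-M},\qquad 1\le M\le20\log N .
\]
Discarding the event corresponding to $M=20\log N$ yields both claims.
\end{proof}

\subsection{Conclusion of the estimates for $\Lambda$}

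\begin{prop}\label{Pdyn}
There exist a bounded function $c(t)$, depending on $N$, and functions $Q_t(Z),R_t(Z)\ge0$ such that, along any trajectory in $\cE$,
\[
\Big|\frac d{dt}\Lambda_t(Z_t)-c(t)\Big|\le Q_t(Z_t)+R_t(Z_t),
\]
where $R_t$ is negligible and $\Et e^{Q_t/C}\le C$.
\end{prop}

\begin{proof}
\emph{Step 1: the derivative.} Let $\cA=\partial_t+v\partial_x+E\partial_v$, and let $\cA'$ be the operator $v'\partial_{x'}+E(x')\partial_{v'}$. We have $\cA h=0$ and
\[
\se-E=K*\xi-E_\ell,\qquad E_\ell=-U_\ell*\partial_x\rho=O(\ell^{1-s}).
\]
Write $\cB=\cB_1+\cB_2$. Proposition \ref{Pdress}, \eqref{kin} and $\int f\,\partial_vh\,dv=0$ give
\begin{align*}
N\frac d{dt}\pair{h,\tilde\mu}&=N\pair{(K*\xi-E_\ell)\partial_vh,\tilde\xi}+\cB(g),\\
\frac N2\frac d{dt}\pair{\psi,\tilde\xi^{\otimes2}}&=\frac N2\pair{(\cA+\cA')\psi,\tilde\xi^{\otimes2}}+N\pair{(K*\xi-E_\ell)\partial_v\phi,\tilde\mu}+\cB(\phi).
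\end{align*}
Recall that $K*\xi=K*\tilde\xi$, that $K=-V'-(U-U_r)'$ is odd, and that
\[
(v-v')\,q=\partial_vh(z)-\partial_vh(z')+g_{x'}[v,v']-g_x[v,v'].
\]
Symmetrizing the term $\pair{(K*\xi)\partial_vh,\tilde\xi}$ and writing $\tilde\mu=f+\tilde\xi$, we find
\begin{equation}\label{dL}
\dot\Lambda=N\pair{k,\tilde\xi^{\otimes2}}+N\pair{(K*\xi)\partial_v\phi,\tilde\xi}-N\pair{E_\ell\partial_vh,\tilde\xi}-N\pair{E_\ell\partial_v\phi,\tilde\mu}+\cB(g)+\cB(\phi).
\end{equation}
Here $k$ is the symmetric part of $\frac12k_1+k_2$, with
\begin{align*}
k_1(z,z')&=V'(x-x')\big(g_{x'}[v,v']-g_x[v,v']\big)+V(x-x')(\cA+\cA')q\\
&\qquad-(U-U_r)'(x-x')\big(\partial_vh(z)-\partial_vh(z')\big),\\
k_2(z,z')&=\int_\T K(y-x)V(y-x')\,\Theta(y,z')\,dy,\qquad \Theta(y,z')=\int_\R(\partial_vq)(y,u,z')f(y,u)\,du .
\end{align*}

\emph{Step 2: the quadratic term.} We claim that
\begin{equation}\label{kb}
|k|\le C(\ell+|x-x'|)^{-2s}+C|v|+C|v'|,\qquad |\partial_v^2\partial_{v'}^jk|\le C(\ell+|x-x'|)^{-2s}\quad(j\le2).
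\end{equation}
In the first term of $k_1$, the difference is $O(|x-x'|)$, with its velocity derivatives. For the second term, \eqref{geq} and the Leibniz rule for divided differences give
\[
(\partial_t+v\partial_x)\big(g_x[v,v,v']\big)=-(\partial_xg)_x[v,v']-E(x)(\partial_vg)_x[v,v,v'].
\]
Hence $(\cA+\cA')q$ is bounded with its velocity derivatives. The third term is harmless, since $r$ is fixed.

For $k_2$, note that $\Theta$ and its $v'$-derivatives are bounded and Lipschitz in $y$. Put $d=\ell+|x-x'|$. On $\{|y-x|\le d/2\}$ we use that $K$ is odd and that $V(y-x')\Theta$ is $Cd^{-1-s}$-Lipschitz, which gives a contribution $O(d^{-2s})$. On the complement, \eqref{KV} gives the same bound directly. This proves \eqref{kb}.

By \eqref{taylor}, \eqref{sumw} and Lemma \ref{tests} applied to $\partial_v^2k$,
\[
N\pair{k,\tilde\xi^{\otimes2}}-N\pair{k,\xi^{\otimes2}}=N\pair{k,\Delta\otimes(2\xi+\Delta)}\prec\varsigma\sum_i\sigma_i\le C\varsigma\cX .
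\]
This is negligible by Lemma \ref{typ}(iv). The diagonal term in \eqref{UV} has variance $O(N^{-1}\ell^{-4s})$, so it is almost deterministic.

It remains to consider $Y[k]$. Since $6s<1$, we have $\norm k_3\le C$. Let $k'=k\one_{|k|\le N^{1/4}}$. Then $\Et|Y[k-k']|\le C\norm{k-k'}_2\le CN^{-1/8}$. Lemma \ref{GLZ} gives $\Pt(|Y[k']|>CM)\le Ce^{-M}$ for $1\le M\le N^{1/4}$. Thus
\[
Q_t=\min\big(|Y[k']|,N^{1/4}\big)
\]
satisfies $\Et e^{Q_t/C}\le C$, while $\Et(|Y[k']|-Q_t)\le N^{-1/4}\Et Y[k']^2\le CN^{-1/4}$. To finish the proof, we show that all the other terms of \eqref{dL} are almost deterministic.

\emph{Step 3: the cubic term.} With $k_3(z,z',z'')=K(x-x'')\partial_v\psi(z,z')$, we have
\[
N\pair{(K*\xi)\partial_v\phi,\tilde\xi}=N\pair{(K*\xi)\partial_v\phi,\Delta}+N\pair{k_3,\xi\otimes\Delta\otimes\xi}+N\pair{k_3,\xi^{\otimes3}}.
\]
The first term is $\prec\ell^{-s}\varsigma\sum\sigma_i\le C\varsigma\cX$.

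For the second, fix $z'$ and consider $\partial_{v'}^2k_3$ as a kernel in $(z,z'')$. By \eqref{KV} and \eqref{exps}, its $L^2$ norm is $O(N^{1/2})$ and its supremum is $O(N)$. It vanishes for $z=z''$, and its integral in either variable is $O(\ell^{-2s})$. Hence \eqref{UV}, Lemma \ref{GLZ} and a net argument give
\[
\sup_{x',\,|v'|\le N}\big|\pair{\partial_{v'}^2k_3(\cdot,z',\cdot),\xi^{\otimes2}}\big|\prec N^{-1/2}.
\]
By \eqref{taylor}, the second term is $\prec N^{-1/2}\sum\sigma_i\le C\varsigma\cX$.

The third term equals $N^{-2}\sum_{i,j,m}\bar k_3(z_i,z_j,z_m)$. We have $\norm{k_3}_2^2+\norm{k_3}_\infty\le C\ell^{-1-2s}=CN^{1-3\kappa/2}$. By \eqref{var}, the distinct indices contribute $O(N^{-3\kappa/4})$ in $L^2$. The indices $i=j=m$ contribute $O(N^{-3\kappa/2})$.

When exactly two indices coincide, we get three sums $N^{-2}\sum^*b(z_i,z_j)$, where $z_j$ is the repeated variable and $b$ has mean zero in $z_i$. The integral of $|b|$ in the repeated variable is $O(\ell^{-2s})$. Indeed, the terms of $\bar k_3$ in which $z$ or $z''$ has been integrated are $O(\ell^{-2s})$. The other terms are bounded by $C\ell^{-s}|K(x-x'')|$, which vanishes if $z=z''$ and otherwise has integral $O(\ell^{-2s})$ in the repeated variable. By \eqref{var}, these three centered sums have variance $O(N^{-3\kappa}+N^{-1}\ell^{-4s})$. The cubic term is therefore negligible.

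\emph{Step 4: the terms containing $E_\ell$.} The $L^2$ norm of $N\pair{E_\ell\partial_vh,\xi}$ is $O(\sqrt N\ell^{1-s})=O(N^{-1/8})$. Furthermore,
\[
|N\pair{E_\ell\partial_vh,\Delta}|\le C\ell^{1-s}\sum_i\sigma_i\le C\varsigma\cX,\qquad N\pair{E_\ell\partial_v\phi,\tilde\mu}\prec N\ell^{1-s}\varsigma\le\varsigma\cX .
\]
All three are negligible.

\emph{Step 5: the terms $\cB(g)$ and $\cB(\phi)$.} Proposition \ref{Pdress} and Lemma \ref{tests} show that
\[
\cB(g)-\cB_1^0(g)-\cB_2^0(g),\qquad \cB_2(\phi),\qquad \cB_1(\phi-\phi^0),\qquad (\cB_1-\cB_1^0)(\phi^0)
\]
are all $\prec\varsigma\cX$. By Lemma \ref{short}, it now suffices to check that $\cB_1^0(g)$, $\cB_2^0(g)$ and $\cB_1^0(\phi^0)$ are short-range statistics.

This is clear for $\cB_1^0(g)$, and it follows from \eqref{sumw} for the triple sum in $\cB_2^0(g)$. In the remaining sums we expand
\[
\se=\frac1N\sum_mK(\cdot-x_m),\qquad \phi^0=\frac1N\sum_m\psi(\cdot,z_m)-\int\psi(\cdot,z')f(z')\,dz' .
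\]
By \eqref{KV}, the term with indices $i,j,m$ is bounded by
\[
CN^{-2}\,\one_{|x_{ij}|\le\ell}\,|x_{ij}|^{-s}(\ell+|x_{im}|)^{-1-s}.
\]
This is at most $CN^{-2}\omega_3$ when $m\notin\{i,j\}$, and at most $CN^{-1}\omega_2$ when $m\in\{i,j\}$. The integral against $f$ gives terms bounded by $CN^{-1}\ell^{-s}|x_{ij}|^{-s}\one_{|x_{ij}|\le\ell}\le CN^{-1}\omega_2$. This ends the proof.
\end{proof}

\section{End of the proof of Theorem 2}

We return to the setting of Section 2.2. The deterministic terms of Propositions \ref{Pstatic} and \ref{Pdyn} are gathered in
\[
\beta(t)=\int_0^tc(u)\,du-a(t).
\]
For each $N$ this function is bounded, but we do not yet know that its oscillation is bounded uniformly in $N$. Along a trajectory in $\cE$ with $\cP(Z_{t_*})=0$, the definition of $\Psi_t$ gives
\begin{equation}\label{id}
\tilde L_t=\beta(t_*)-\beta(t)+\Psi_t-\Psi_{t_*}-\int_{t_*}^t\big(\dot\Lambda-c\big)\,du .
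\end{equation}

\begin{prop}\label{Pboot}
There are $C_1,\varepsilon_1>0$ such that the following holds for $N$ large. Let $t_*,t^*\in[0,T]$ and $1\le B\le\varepsilon_1\log N$. Assume that $\beta(t_*)-\beta(t)\le B$ for all $t\in[0,T]$, and that $Z_{t_*}$ has a density bounded by $e^Bf(t_*)^{\otimes N}$. Then
\[
\mathbb P\big(L_{t^*}\le\beta(t_*)-\beta(t^*)+C_1B\big)\ge\tfrac12 .
\]
\end{prop}

\begin{proof}
We treat the case $t_*<t^*$. The case $t^*<t_*$ is identical after reversing the order of times, and the case of equality is trivial. We take $\varepsilon_1\le\varepsilon/4$.

Let $\mathcal I$ be the event that $Z_{t_*}\in\cG_{t_*}$ and that no particle is close at time $t_*$. Then $\mathbb P(\mathcal I^c)\le CN^{\varepsilon-1/2}$. In the rest of the proof, all events and expectations are restricted to $\mathcal I$.

Set $t_n=t_*+nN^{-10}(t^*-t_*)$ for $0\le n\le N^{10}$. Let $\tau$ be the first $t_n$ at which $Z_{t_n}\notin\cG_{t_n}$ or $\tilde L_{t_n}>\varepsilon\log N$, with $\tau=\infty$ if there is none. Note that $\tau>t_*$. If $t_n<t\le t_{n+1}$ and $t\le\tau$, then $\tau>t_n$, and Lemma \ref{slow} gives
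\begin{equation}\label{Lb}
L_t\le\tilde L_t\le\tilde L_{t_n}+C\le\varepsilon\log N+C .
\end{equation}
By \eqref{dom}, it follows that for every $\Phi\ge0$,
\begin{equation}\label{transfer}
\mathbb E[\one_{t\le\tau}\Phi(Z_t)]\le CN^{2\varepsilon}\,\Et[\one_\cE\Phi].
\end{equation}

We introduce the finite quantities
\[
S_t=\int_{t_*}^{\min(t,\tau)}(Q_u+R_u)\,du,\qquad m_n=\mathbb E\big[\one_{\tau>t_n}\tilde L_{t_n}^+\big].
\]
For $t_n\le\tau$, \eqref{id} and Proposition \ref{Pdyn} give
\begin{equation}\label{LS}
\tilde L_{t_n}\le\beta(t_*)-\beta(t_n)+S_{t_n}+|\Psi_{t_n}|+|\Psi_{t_*}| .
\end{equation}
Apply \eqref{ent} with $\Phi=\one_{\cG_{t_n}}e^{2|\Psi_{t_n}|}$. By Proposition \ref{Pstatic},
\begin{equation}\label{Psib}
2\,\mathbb E\big[\one_{\tau>t_n}|\Psi_{t_n}|\big]\le B+m_n+C .
\end{equation}
Since $m_0=0$, we deduce from \eqref{LS} and \eqref{Psib} that $m_n\le CB+2\,\mathbb ES_{t_n}$.

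Now let $t_n<t\le t_{n+1}$. We estimate $Q_t$ by \eqref{ent} and \eqref{Lb}, and $R_t$ by \eqref{transfer}. As $2\varepsilon=\kappa/2$, we get
\[
\mathbb E[\one_{t\le\tau}(Q_t+R_t)]\le C(B+m_n)+CN^{2\varepsilon-\kappa/2}\le C(B+\mathbb ES_t).
\]
Gronwall's lemma yields $\mathbb ES_{t^*}\le CB$, and then $m_n\le CB$ for all $n$.

We can now show that stopping is unlikely. By \eqref{transfer} and Proposition \ref{Pstatic}, the probability that $Z_{t_n}\notin\cG_{t_n}$ for some $t_n\le\tau$ is at most $CN^{10+2\varepsilon-20}$. Outside this event, $\tau<\infty$ and \eqref{LS} imply
\[
\varepsilon\log N<B+S_{t^*}+\tfrac\varepsilon2\log N,
\]
hence $S_{t^*}\ge\frac\varepsilon4\log N$. By Markov's inequality this has probability at most $1/8$ if $\varepsilon_1$ is small enough.

Finally, by \eqref{Psib} the expectation of $\one_{\tau=\infty}(S_{t^*}+|\Psi_{t^*}|+|\Psi_{t_*}|)$ is at most $CB$. This variable therefore exceeds $C_1B$ with probability at most $1/8$, for $C_1$ large. We conclude with \eqref{LS} at time $t^*$.
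\end{proof}

We use Proposition \ref{Pboot} twice. First choose $t_*$ with $\beta(t_*)\le\inf\beta+1$, take $B=1$, and let $Z_{t_*}$ have density $f(t_*)^{\otimes N}$. For this law $\mathbb Ee^{-L_{t^*}}=1$, so that $\mathbb P(L_{t^*}\le-M)\le e^{-M}$ for every $M$. The proposition then forces $\beta(t^*)-\beta(t_*)\le C_1+\log2$ for all $t^*$. Thus
\[
\sup\beta-\inf\beta\le C_2,
\]
with $C_2\ge1$ independent of $N$.

Next take $t_*=0$ and the initial density $(f^0)^{\otimes N}$. Let $C_2\le B\le\varepsilon_1\log N$, and consider the event $A=\{L_t>(C_1+1)B\}$. If $\mathbb P(A)\ge e^{-B}$, the initial law conditioned on $A$ satisfies the assumptions of Proposition \ref{Pboot}. Under this law we would have $L_t\le C_2+C_1B$ with probability at least $1/2$, which contradicts the definition of $A$. Hence
\[
\mathbb P\big(L_t>(C_1+1)B\big)\le e^{-B},\qquad C_2\le B\le\varepsilon_1\log N .
\]
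Theorem \ref{T2} follows. \qed

\section{The mean-field limit}

\subsection{Convergence of the marginals and of the empirical measure}

Fix $t$, and regard $L=\log(F_N(t)/f(t)^{\otimes N})$ as a symmetric function on $\Omega^N$. Let $F'=p^{-1}\one_{L\le\log N}F_N(t)$, where $p$ is the normalizing constant. Theorem \ref{T2} gives $1-p\le CN^{-1/C}$ and
\[
\int F'\log\frac{F'}{f(t)^{\otimes N}}\le\frac1p\int_0^{\log N}\mathbb P(L_t>M)\,dM-\log p\le C .
\]
Relative entropy with respect to a product measure is superadditive, and $F'$ is symmetric. The relative entropy of the $n$-particle marginal of $F'$ is therefore at most $Cn/N$. Pinsker's inequality and $\norm{F_N(t)-F'}_{L^1}=2(1-p)$ give \eqref{chaos}.

For any measurable set $A\subset\Omega^N$ we have
\[
\mathbb P(Z_t\in A)\le e^{M^2/4}\,\Pt(A)+\mathbb P(L_t>M^2/4).
\]
If $A$ is the set appearing in \eqref{fluct}, Hoeffding's inequality gives $\Pt(A)\le2e^{-M^2/2}$. This proves \eqref{fluct}.

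\subsection{Existence of the limit solution}

Splitting the Fourier integral at $|x|=1/|k|$, we see that (A1) implies $|\widehat U(k)|\le C|k|^{s-1}$ for $k\ne0$. The mean of $U$ plays no role in \eqref{V}. We may thus apply \cite[Theorem 1]{Ch} with $\alpha=1-s$. In dimension one it gives the following: if $m\ge5$ and $(1+v^2)^2\partial^\iota f^0\in L^2$ for $|\iota|\le m$, then for some $T>0$ there is a solution of \eqref{V} with $(1+v^2)^2\partial^\iota f\in C([0,T];L^2)$ for $|\iota|\le m-1$.

We take $m=30$. Then $W=U*\rho$ and $\partial_tW=-U*\partial_x\int vf\,dv$ belong to $C([0,T];C^{22}(\T))$. Let $\mathsf z(u)=(\mathsf x(u),\mathsf v(u))$ be the characteristic passing through $z$ at time $t$. Its derivatives in $z$ of orders $1$ to $20$ are bounded. Along it $f$ is constant, and the derivative of $\mathsf v^2/2+W$ is $\partial_tW$. Hence $f=e^{-v^2/2+g}$ with
\[
g(t,z)=g^0(\mathsf z(0))+W(0,\mathsf x(0))-W(t,x)+\int_0^t(\partial_tW)(u,\mathsf x(u))\,du .
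\]
This function satisfies (A2), and the proof of Theorem \ref{T1} is complete. \qed

\end{document}
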